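\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bo}{\mathbf{0}}
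\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bzeta}{\boldsymbol{\zeta}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\mon}{mon}

\title{The PCP Theorem with Polynomially Small Error\\ and $O(\log\log n)$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that graph 3-coloring has a probabilistically checkable proof with perfect completeness and soundness error $1/n$, whose verifier tosses $O(\log n)$ coins and makes $O(\log\log n)$ queries to a proof over an alphabet of size at most $n$. The best previous bound on the number of queries in this regime was $(\log\log n)^{O(1)}$, due to Dinur, Harsha and Kindler (STOC 2015). The bound $O(\log\log n)$ was known only for interactive oracle proofs. More generally, for every $1\le t\le\log\log n$, we show that $O(t)$ queries suffice for error $\eps=2^{-(\log n)^{1-1/t}}$ over an alphabet of size $\poly(1/\eps)$. The case $t=1$ of this statement is the PCP theorem. The new ingredient is a way to schedule a long chain of degree reductions so that a cheating prover must be lucky on a constant fraction of the verifier's coins, where previously one lucky step was enough.
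\end{abstract}

\tableofcontents

\section{Introduction}

The PCP theorem~\cite{AS98,ALMSS98} says that 3-colorability of an $n$-vertex graph can be verified with $O(\log n)$ coins and a constant number of queries to a proof, with a constant probability of catching a false claim. Amireddy, Behera, Srinivasan, Sudan and Willumsgaard~\cite{ABSSW26b} recently gave a short algebraic proof of it. Their verifier reduces the problem to evaluating a few low-degree polynomials, restricts each polynomial to a line, and re-encodes the restriction as a polynomial of much lower degree in more variables. In this work we ask how small the soundness error of such a verifier can be made.

With $O(\log n)$ coins, the natural limit is $1/\poly(n)$. Randomness-efficient repetition of the PCP theorem reaches this limit with $O(\log n)$ queries. The \emph{sliding scale conjecture} of Bellare, Goldwasser, Lund and Russell~\cite{BGLR93} asserts that $O(1)$ queries suffice for every error $\eps\ge 1/\poly(n)$, if the proof is written over an alphabet of size $\poly(1/\eps)$.

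\paragraph{Earlier work on small error:}
Raz and Safra~\cite{RS97} and Arora and Sudan~\cite{AS03} proved the conjecture for $\eps\geq 2^{-(\log n)^{c}}$ with some constant $c>0$. Dinur, Fischer, Kindler, Raz and Safra~\cite{DFKRS11} extended this to every constant $c<1$. Dinur, Harsha and Kindler~\cite{DHK15} allowed a growing number of composition steps, and obtained $O(\log\log n)$ queries with error $n^{-1/(\log\log n)^{O(1)}}$. Repeating their verifier gives polynomially small error with $(\log\log n)^{O(1)}$ queries. To our knowledge this has remained the best bound. Arnon, Chiesa and Yogev~\cite{ACY23} reached error $1/n$ with $O(\log\log n)$ queries in the stronger model of \emph{interactive} oracle proofs, using $O(\log\log n)$ rounds. Progress on proof length, such as the recent work of Gay and Jeronimo~\cite{GJ26} at constant soundness, concerns a different parameter.

\paragraph{The bottleneck:}
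A degree reduction replaces a claim about a polynomial of degree $d$ by a claim about a polynomial of degree about $\sqrt d$. Over a field $\K$ it costs $O(\log|\K|)$ coins and $O(1)$ queries, and it errs with probability $|\K|^{-\Omega(1)}$. Starting from $d=\poly(n)$, we need a chain of $\ell\approx\log\log n$ reductions. Each table in the proof depends on the coins of the earlier steps, so the next step needs fresh coins. A typical step therefore gets only $O(\log n)/\ell$ of them. A prover who guesses the coins of \emph{one} step turns a false claim into a true one, and so the error is at least $n^{-O(1/\ell)}$. Giving every step $\log n$ coins would raise the proof length to $n^{\Theta(\log\log n)}$. Indeed, \cite{DHK15} argue that an error of the form $n^{-1/(\log\log n)^{O(1)}}$ is the limit of composing the standard Reed--Muller and Hadamard building blocks.

\paragraph{Our result and ideas:}
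We remove this loss. Theorem~\ref{thm:main} gives $O(t)$ queries and error $2^{-(\log n)^{1-1/t}}$ for every $t\le\log\log n$, with constants that do not depend on $t$. Its last case gives the final row of the following table. Every row has perfect completeness and uses $O(\log n)$ coins.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{llll}
 & Queries & Error $\eps$ & Alphabet size\\ \hline
\cite{ALMSS98,ABSSW26b} & $O(1)$ & $1/2$ & $2$\\
\quad with repetition & $O(\log n)$ & $1/n$ & $2$\\
\cite{DFKRS11}, constant $t$ & $O(t)$ & $2^{-(\log n)^{1-1/t}}$ & $\poly(1/\eps)$\\
\cite{DHK15} & $(\log\log n)^{O(1)}$ & $1/\poly(n)$ & $n^{1/(\log\log n)^{O(1)}}$\\
This work & $O(\log\log n)$ & $1/n$ & $n$
\end{tabular}
\end{center}

Picture the coins laid out along a time axis of length $O(\ell)$. For each dyadic interval of time, we allow a degree reduction that uses the coins of that interval, over a field whose size matches their number. A \emph{thread} is a sequence of $\ell$ consecutive intervals in which neighbors differ in length by a factor of at most two. The verifier runs the chain of reductions along \emph{all} threads, on the same coins, and accepts only if all of them accept.

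Call an interval bad if the prover gets lucky in it. The probability of this is exponentially small in the number of coins in the interval. So, except with polynomially small probability, bad intervals cover only a small fraction of the time axis. When they do, some thread contains no bad interval: it crosses the unlucky stretches with a few long steps and makes its progress with short steps elsewhere. That thread rejects.

There are $2^{O(\ell)}$ threads but only $O(\ell)$ intervals. We arrange that all threads ending in the same interval read their tables at the same locations, so that $O(1)$ queries per interval serve all of them. The answers are then $\poly(\log n)$ bits long. Two more applications of the same construction shorten them, at a constant-factor cost in the number of queries.

\paragraph{Comparison with earlier work:}
The contribution of this paper is the schedule of threads and its analysis (Section~\ref{sec:scheme}). The individual steps adapt known tools. Restricting to a surface through prescribed points and then re-encoding is the method of \cite{ALMSS98,RS97,DFKRS11}. Singling out one member of a list by its value at a random point is the out-of-domain sampling of \cite{BGKS20}. Our arithmetization uses the vanishing certificates of \cite{BS08,ABSSW26a,ABSSW26b}, and the decoding argument in Section~\ref{sec:shrink} is that of \cite{DHK15}. The graph of intervals is in the spirit of the depth-robust graphs of Erd\H{o}s, Graham and Szemer\'edi~\cite{EGS75}, and the surviving thread is a Whitney-type decomposition.

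The sliding scale conjecture remains open. Unlike \cite{ABSSW26b}, we use proof composition. Our alphabet is polynomial in size, as the conjecture permits, and is larger than that of \cite{DHK15}. Splitting our symbols recovers an alphabet like theirs with $(\log\log n)^{O(1)}$ queries.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} fixes definitions and states the main theorem. Section~\ref{sec:tools} describes the two operations that make up a degree reduction. Section~\ref{sec:scheme} combines them along threads into a scheme for verifying evaluations of a committed polynomial. Section~\ref{sec:shrink} uses such a scheme to shrink an arbitrary verifier, and Section~\ref{sec:pcp} proves the main theorem. Two routine proofs appear in Appendix~\ref{app:proofs}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and degree means total degree unless stated otherwise. Throughout, $\F$ is the field with $2^w$ elements, where $w$ is a power of two, and $\K$ denotes a subfield of $\F$. Polynomials have coefficients in $\F$ unless stated otherwise. In Sections~\ref{sec:tools}--\ref{sec:shrink}, every field is assumed to be larger than a suitable absolute constant. The \emph{agreement} of two functions is the fraction of their domain on which they are equal.

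\subsection{PCPs}

\begin{definition}[Verifier over $\F$]
A proof is a collection of \emph{positions}. Each position holds a vector over $\F$ of a prescribed length, called its \emph{width}. From its input and its coins, a verifier computes a list of positions to query, and a circuit whose input wires carry the field elements stored there. Each gate computes $c_0+c_1x+c_2y+c_3xy$ from two earlier wires $x,y$, with constants $c_i\in\F$. Some gates are marked as outputs, and the verifier accepts if all outputs are zero. The \emph{size} of the verifier is an upper bound on the number of wires, counting both inputs and gates.

The verifier has \emph{perfect completeness} if every yes-instance has a proof that is always accepted. It has \emph{error} $\eps$ if, on no-instances, every proof is accepted with probability at most $\eps$.
\end{definition}

A verifier of size $S$ reads at most $S$ field elements. It is therefore an ordinary non-adaptive PCP verifier making at most $S$ queries over the alphabet $\F$. Each verifier below can be implemented by brute force in time polynomial in $n$, $|\F|$ and $2^r$, where $r$ is its number of coins. We discard positions that are never queried, so the same bound holds for the proof length.

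\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that the following holds for every $n$ and every integer $t$ with $1\le t\le\log\log n$. Let $\eps=2^{-(\log n)^{1-1/t}}$. Then 3-colorability of $n$-vertex graphs has a non-adaptive PCP verifier with perfect completeness and error $\eps$ that runs in time $\poly(n)$, tosses at most $C\log n$ coins, and makes at most $Ct$ queries to a proof over an alphabet of size at most $(1/\eps)^C$.
\end{theorem}

The case $t=1$ is the PCP theorem, which we quote from \cite{ALMSS98,ABSSW26b}. We prove the cases $t\ge2$ without using it. For constant $t$ they are due to \cite{DFKRS11}.

\begin{corollary}\label{cor:main}
3-colorability, and hence every language in $\mathsf{NP}$, has a PCP verifier with perfect completeness and error $1/n$ that tosses $O(\log n)$ coins and makes $O(\log\log n)$ queries to a proof over an alphabet of size at most $n$.
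\end{corollary}
\begin{proof}
For $t=\lfloor\log\log n\rfloor$ we have $(\log n)^{1/t}\le4$, so $1/n\le\eps\le n^{-1/4}$. Run the verifier four times independently, and write each symbol as $O(1)$ strings of $\lfloor\log n\rfloor$ bits.
\end{proof}

\subsection{Polynomials and the Low-Degree Test}

We use the polynomial distance lemma without comment: a nonzero polynomial of degree at most $D$ vanishes on at most a $D/|\K|$ fraction of $\K^m$. It has the following standard consequence, proved in Appendix~\ref{app:proofs}.

\begin{fact}[List size]\label{fact:list}
Let $T:\K^m\to\F$ and $0<\delta\le1$. If $D/|\K|\le\delta^2/5$, then at most $2/\delta$ polynomials of degree at most $D$ have agreement at least $\delta$ with $T$.
\end{fact}

For $H\subseteq\F$, the \emph{low-degree extension} of a function $H^m\to\F$ is the unique polynomial of individual degree less than $|H|$ that extends it. Write $Z_H(\bX)=\big(\prod_{a\in H}(X_i-a)\big)_{i=1}^m$.

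\begin{fact}[Vanishing certificate~\cite{BS08,ABSSW26a,ABSSW26b}]\label{fact:cert}
If $G(\bX)$ vanishes on $H^m$, then there is a $2m$-variate polynomial $M(\bX,\bY)$ with $\deg M\le\deg G$, $M(\bX,\bo)=0$ and $M(\bX,Z_H(\bX))=G(\bX)$. Conversely, these two identities imply that $G$ vanishes on $H^m$.
\end{fact}

The one deep result that we need is the soundness of the line-point test at low agreement.

\begin{theorem}[Harsha, Kumar, Saptharishi and Sudan~{\cite[Section 1.2]{HKSS24}}]\label{thm:ldt}
There is a constant $\tau\in(0,1]$ such that the following holds for every finite field $\F_q$, all $m$ and $d$, and every $\eps_0\in(0,1)$ with $\eps_0>(d/q)^\tau$. Let $f:\F_q^m\to\F_q$, and assign to each line $L$ a univariate polynomial $P_L$ over $\F_q$ of degree at most $d$. Suppose that $f(\by)=P_L(\by)$ with probability at least $\eps>\eps_0$, for a random point $\by$ and a random line $L$ through it. Then some $m$-variate polynomial over $\F_q$ of degree at most $d$ has agreement at least $\eps-\eps_0$ with $f$.
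\end{theorem}

We fix the constants $\alpha=\tau/20$ and $\beta=\alpha/100$ for the rest of the paper.

\section{Two Operations on Polynomials}\label{sec:tools}

A degree reduction first restricts an $m$-variate polynomial to a surface, and then re-encodes the resulting bivariate polynomial in $m$ variables. Our polynomials always have coefficients in the large field $\F$. To save coins, they are tabulated and tested only over a subfield $\K$.

\subsection{Restricting to a Surface}\label{sec:surface}

Let $q=|\K|$ and $1\le D\le q^{1/10}$. For a table $T:\K^m\to\F$, define
\[
\cL_D(T)=\{P\in\F[X_1,\dots,X_m]:\ \deg P\le D,\ \text{and $P$ has agreement at least $q^{-\alpha}$ with $T$}\}.
\]
Fact~\ref{fact:list} gives $|\cL_D(T)|\le2q^{\alpha}\le q^{1/10}$. A point $\by\in\K^m$ is \emph{explained} if $T(\by)=P(\by)$ for some $P\in\cL_D(T)$. The next lemma follows from Theorem~\ref{thm:ldt} by standard manipulations, which we give in Appendix~\ref{app:proofs}.

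\begin{lemma}[Line test]\label{lem:line}
For every family $(g_{\ba,\bb})_{\ba,\bb\in\K^m}$ of univariate polynomials of degree at most $D$,
\[
\Pr_{\ba,\bb\in\K^m,\ \lambda\in\K}\big[\,g_{\ba,\bb}(\lambda)=T(\ba+\lambda\bb)\ \text{and $\ba+\lambda\bb$ is not explained}\,\big]\le6q^{-\alpha}.
\]
\end{lemma}

We now pass a surface defined over $\K$ through given points $\bx_1,\dots,\bx_r\in\F^m$, which need not lie in $\K^m$. Let $s=[\F:\K]$, and suppose that $rs+1\le q^{1/10}$. At least half of the elements of $\F$ generate $\F$ over $\K$, and each has $s$ conjugates. So we can fix generators $\theta_1,\dots,\theta_r$ with distinct minimal polynomials over $\K$. Let $Z\in\K[U]$ be the product of these minimal polynomials. By the Chinese remainder theorem, there is a unique $\gamma\in\K[U]^m$ of degree less than $rs$ with $\gamma(\theta_j)=\bx_j$ for all $j$. For $\ba,\bb\in\K^m$, the \emph{surface through $\bx_1,\dots,\bx_r$} is
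\[
\Gamma_{\ba,\bb}(U,V)=\gamma(U)+Z(U)\cdot(\ba+V\bb).
\]
It has degree at most $rs+1$, it maps $\K^2$ into $\K^m$, and it satisfies $\Gamma_{\ba,\bb}(\theta_j,0)=\bx_j$.

\begin{lemma}[Surface test]\label{lem:surface}
For every family $(g_{\ba,\bb})_{\ba,\bb\in\K^m}$ of bivariate polynomials of degree at most $D$,
\[
\Pr_{\ba,\bb\in\K^m,\ u,\lambda\in\K}\Big[\,g_{\ba,\bb}(u,\lambda)=T(\Gamma_{\ba,\bb}(u,\lambda))\ \text{and}\ g_{\ba,\bb}\ne P\circ\Gamma_{\ba,\bb}\ \text{for all }P\in\cL_D(T)\Big]\le7q^{-\alpha}.
\]
\end{lemma}
\begin{proof}
Write $\by=\Gamma_{\ba,\bb}(u,\lambda)$. The probability that $Z(u)=0$ is at most $q^{-9/10}$. For each other $u$, the map $(\ba,\bb)\mapsto(\gamma(u)+Z(u)\ba,\,Z(u)\bb)$ is a bijection of $\K^{2m}$. Lemma~\ref{lem:line}, applied to the polynomials $g_{\ba,\bb}(u,\cdot)$, then shows that the event occurs with $\by$ unexplained with probability at most $6q^{-\alpha}$.

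If the event occurs with $\by$ explained, then for some $P\in\cL_D(T)$ the nonzero polynomial $g_{\ba,\bb}-P\circ\Gamma_{\ba,\bb}$ vanishes at $(u,\lambda)$. This polynomial has degree at most $q^{1/5}$ and does not depend on $(u,\lambda)$. A union bound over $P$ gives probability at most $q^{-7/10}$. The three bounds sum to at most $7q^{-\alpha}$.
\end{proof}

\subsection{Re-encoding a Bivariate Polynomial}\label{sec:kronecker}

We use the inverse Kronecker map, as in \cite{DFKRS11}. The set-multilinear encoding of \cite{ABSSW26b} is a variant of it.

\begin{definition}\label{def:kron}
Let $m=2\mu$ and $e\ge1$, and put $h=\lfloor e^{1/\mu}\rfloor+1$, so that $e<h^\mu$. For $g\in\F[U,V]$ of degree at most $e$, let $\Psi(g)$ be the $m$-variate polynomial obtained by replacing each monomial $U^aV^b$ by $\prod_{j=0}^{\mu-1}X_j^{a_j}Y_j^{b_j}$. Here $a_j$ and $b_j$ are the base-$h$ digits of $a$ and $b$. Let $\Phi:\F^2\to\F^m$ be the map given by $(X_j,Y_j)=(U^{h^j},V^{h^j})$ when $h^j\le e$, and by $(X_j,Y_j)=(0,0)$ otherwise.
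\end{definition}

The variables that $\Phi$ sets to zero do not occur in $\Psi(g)$. This gives the following.

\begin{observation}\label{obs:kron}
We have $\deg\Psi(g)\le mh$ and $\Psi(g)\circ\Phi=g$. Moreover, $\deg(P\circ\Phi)\le e\cdot\deg P$ for every $m$-variate polynomial $P$.
\end{observation}

\section{Verifying Evaluations with Small Error}\label{sec:scheme}

In this section the prover commits to a polynomial and later proves its values at a few points. Our application needs seven points, so we fix that number.

\begin{definition}[Evaluation scheme]\label{def:scheme}
An \emph{evaluation scheme for $(m,d)$} is a verifier that is given points $\bx_1,\dots,\bx_7\in\F^m$ and values $v_1,\dots,v_7\in\F$. Its proof has two parts, a \emph{commitment} and an \emph{opening}. Its queries and its circuit depend only on the points and the coins, and the values are additional inputs to the circuit. We require the following.
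\begin{enumerate}
\item \textbf{Completeness:} Every $m$-variate $P$ of degree at most $d$ has a commitment such that, for all points, some opening makes the verifier always accept the values $v_j=P(\bx_j)$.
\item \textbf{Soundness:} Every commitment determines a list of at most $|\F|^{1/10}$ polynomials in $m$ variables, each of degree at most $|\F|^{1/10}$, with this property. For all points and values, if no $P$ in the list satisfies $P(\bx_j)=v_j$ for all $j$, then every opening is accepted with probability at most $|\F|^{-\beta}$.
\end{enumerate}
\end{definition}

\subsection{Warmup: Polynomials with Few Coefficients}

If we can afford a random field element for every coefficient, then the Hadamard code and a single surface suffice.

\begin{lemma}\label{lem:had}
Let $d\le|\F|^{1/40}$ and $M=\binom{m+d}{m}$. There is an evaluation scheme for $(m,d)$ with $O(Mw)$ coins, two queries, and size $O(1)$.
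\end{lemma}
\begin{proof}
Let $\mon(\bx)\in\F^M$ list the values at $\bx$ of all monomials of degree at most $d$. Then $P=\widetilde P\circ\mon$ for a linear form $\widetilde P$. The commitment is a table $T:\F^M\to\F$, which should be $\widetilde P$. Take $\K=\F$, and let $\Gamma_{\ba,\bb}$ be the surface through $\mon(\bx_1),\dots,\mon(\bx_7)$. It has degree at most $8$. For each $(\ba,\bb)$, the opening has one position holding a bivariate polynomial $g_{\ba,\bb}$ of degree at most $8$, which should be $\widetilde P\circ\Gamma_{\ba,\bb}$.

The verifier samples $\ba,\bb,u,\lambda$. It checks that $g_{\ba,\bb}(\theta_j,0)=v_j$ for all $j$, and that $g_{\ba,\bb}(u,\lambda)=T(\Gamma_{\ba,\bb}(u,\lambda))$. The honest proof passes. For soundness, take the list $\{P'\circ\mon:P'\in\cL_8(T)\}$. If no member takes the claimed values, then acceptance implies the event of Lemma~\ref{lem:surface}. Its probability is at most $7|\F|^{-\alpha}\le|\F|^{-\beta}$.
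\end{proof}

\subsection{The Scheme for High Degree}

The following theorem is the heart of the paper. For constant $m$, it achieves error $|\F|^{-\Omega(1)}$ with $O(\log|\F|)$ coins in total, although it performs about $\log\log d$ degree reductions.

\begin{theorem}\label{thm:scheme}
Let $m$ be even with $4\le m\le w^2$, let $4\le d\le|\F|^{1/40}$, and put
\[
\ell=1+\left\lceil\frac{\log\log d}{\log(m/2)}\right\rceil.
\]
There is an evaluation scheme for $(m,d)$ with $O(mw)$ coins, $O(\ell)$ queries, and size $(m2^\ell)^{O(1)}$.
\end{theorem}

\paragraph{Intervals and threads.}
Let $N$ be the least power of two with $N\ge\max\{16,2\ell\}$. Then $N=O(\ell)=O(\log w)$, so $N$ divides $w$. A \emph{dyadic interval} is an interval $[a2^j,(a+1)2^j)\subseteq[0,2N)$ with integers $a,j\geq0$ and $2^j\le N$. There are fewer than $4N$ of them. We add the \emph{root interval} $I_0=[-N,0)$. For each of these intervals $I$, let $\K_I$ be the subfield of $\F$ with $2^{w|I|/N}$ elements. In particular, $\K_{I_0}=\F$.

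A dyadic interval $J$ \emph{follows} $I$ if it starts where $I$ ends and $|J|/|I|\in\{1/2,1,2\}$. A \emph{thread of length $i$}, for $0\le i\le\ell$, is a sequence $\sigma=(I_0,I_1,\dots,I_i)$ in which each interval follows the previous one. We say that $\sigma$ \emph{ends in} $I_i$. At most three intervals follow any given one, so there are at most $4^\ell\le2^N$ threads. Lengths at most halve along a thread, so
\begin{equation}\label{eq:field}
\log|\K_{I_i}|\ \ge\ \max\{w/2^i,\ w/N\}.
\end{equation}

The property of threads that we need is the following. We prove it in Section~\ref{sec:avoid}.

\begin{lemma}[A thread survives]\label{lem:avoid}
Let $\cB$ be a set of dyadic intervals whose union has length less than $N/16$. Then some thread of length $\ell$ contains no interval of $\cB$.
\end{lemma}

\paragraph{Degrees.}
Put $\mu=m/2$, $\Delta=4^N$ and $d_0=d$. For $0\le i<\ell$, define
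\[
e_i=\Delta d_i,\qquad d_{i+1}=m\big(\lfloor e_i^{1/\mu}\rfloor+1\big),\qquad D_i=e_ie_{i+1}\cdots e_{\ell-1}.
\]
After $i$ steps, the honest polynomial will have degree at most $d_i$, and its restriction to a surface will have degree at most $e_i$. The larger number $D_i$ is the degree that we allow a cheating prover. Let $\Psi_i,\Phi_i$ be the maps of Definition~\ref{def:kron} for $e=e_i$.

\begin{claim}\label{clm:deg}
We have $e_{\ell-1}\le2(2m\Delta)^2$. If a thread of length $i<\ell$ ends in $I$, then both $D_i$ and $\Delta$ are at most $|\K_I|^{1/10}$.
\end{claim}
\begin{proof}
Since $d_{i+1}\le2m(\Delta d_i)^{1/\mu}$ and $\mu\ge2$, induction gives $d_i\le4m^2\Delta\cdot d^{1/\mu^i}$. Thus $e_i\le(2m\Delta)^2d^{1/\mu^i}$. The first assertion follows because $\mu^{\ell-1}\ge\log d$. Next,
\[
\log D_i\ \le\ 2^{1-i}\log d+2\ell\log(2m\Delta)\ \le\ \frac{w}{20\cdot2^i}+O(\log^2w)\ \le\ \frac{w}{20\cdot2^i}+\frac{w}{20N}.
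\]
By \eqref{eq:field}, this is at most $\frac1{10}\log|\K_I|$. Finally, $\Delta\le D_i$.
\end{proof}

\paragraph{Coins.}
The verifier tosses $24mw$ coins and lays them out in order along $[0,2N)$, with $12mw/N$ coins in each unit interval. Divide the coins in a dyadic interval $J$ into three consecutive parts, each with $4m\log|\K_J|$ coins. From the second part we read a uniform point $\bz_J\in\K_J^m$. For each $I$ that $J$ follows, we read uniform $\ba,\bb\in\K_I^m$ from the first part, and uniform $u,\lambda\in\K_I$ from the third part. There are enough coins because $\log|\K_I|\le2\log|\K_J|$. Overlapping intervals share their coins.

\paragraph{Oracles.}
A thread $\sigma$ of length less than $\ell$ that ends in $I$ has a table $T_\sigma:\K_I^m\to\F$. A thread $\sigma$ of length $\ell$ has instead a bivariate polynomial $g_\sigma$ of degree at most $e_{\ell-1}$. The commitment is the table of the thread $(I_0)$.

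The opening holds everything else. For each dyadic interval $J$, and for \emph{each setting of the coins up to the end of the first part of $J$}, it contains:
\begin{itemize}
\item for each $\by\in\K_J^m$, one position holding the values $T_\sigma(\by)$ for all threads $\sigma$ of length less than $\ell$ that end in $J$;
\item one position holding the coefficients of $g_\sigma$ for all threads $\sigma$ of length $\ell$ that end in $J$.
\end{itemize}
The verifier uses the copy selected by its own coins. Thus $T_\sigma$ and $g_\sigma$ may depend on the coins up to the end of the first part of $J$, and on no later coins.

\paragraph{The verifier.}
Each thread of length less than $\ell$ receives a list of \emph{constraints} $(\bx,v)\in\F^m\times\F$. A polynomial $P$ satisfies the constraint $(\bx,v)$ if $P(\bx)=v$.

\begin{algorithm}[Evaluation along all threads]\label{alg:scheme}
Give the thread $(I_0)$ the seven input constraints. Then process all pairs $(I,J)$ such that $J$ follows $I$ and some thread of length less than $\ell$ ends in $I$, in increasing order of the starting point of $J$:
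\begin{enumerate}
\item List, with repetition, the points $\bx_1,\dots,\bx_r$ of the constraints of \emph{all} threads of length less than $\ell$ that end in $I$. Read $\ba,\bb,u,\lambda$ for the pair $(I,J)$. Let $\Gamma=\Gamma_{\ba,\bb}$ be the surface over $\K_I$ through these points, with $\Gamma(\theta_j,0)=\bx_j$.
\item For each thread $\sigma$ of length $i<\ell$ that ends in $I$, let $\sigma'=(\sigma,J)$. Consider these conditions on a bivariate polynomial $g$:
\begin{align}
g(\theta_j,0)&=v\qquad\text{for each constraint $(\bx_j,v)$ of $\sigma$},\label{eq:old}\\
g(u,\lambda)&=T_\sigma(\Gamma(u,\lambda)).\label{eq:new}
\end{align}
\begin{enumerate}
\item If $i+1=\ell$, check that $g_{\sigma'}$ satisfies \eqref{eq:old} and \eqref{eq:new}.
\item If $i+1<\ell$, give $\sigma'$ the constraint $(\Phi_i(\theta_j,0),v)$ for each constraint $(\bx_j,v)$ of $\sigma$. Also give it the two constraints
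\[
\big(\Phi_i(u,\lambda),\ T_\sigma(\Gamma(u,\lambda))\big)\qquad\text{and}\qquad\big(\bz_J,\ T_{\sigma'}(\bz_J)\big).
\]
\end{enumerate}
\end{enumerate}
Accept if all checks pass.
\end{algorithm}

A thread of length $i<\ell$ has $7+2i\le7+N$ constraints. Hence $r\cdot[\F:\K_I]+1\le2^N(7+N)N+1\le\Delta$. By Claim~\ref{clm:deg}, the surface in Step 1 is well defined, and it has degree at most $\Delta$. Using one surface for all threads that end in $I$ is what lets them share a query.

\paragraph{Proof overview.}
We call a thread valid if its constraints are consistent with its table. We show that one step is unlikely to turn an invalid thread into a valid one, with a failure probability exponentially small in the length of the step. Failure probabilities multiply over disjoint intervals. Lemma~\ref{lem:avoid} then supplies a thread that stays invalid to the end.

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
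The points of the constraints, and hence all queries, depend only on the input points and the coins. For each interval $I$, the verifier reads the tables of $I$ at $\bz_I$ and at one further location for each interval that follows $I$. It also reads the polynomials $g_\sigma$ of $I$. This makes at most $20N=O(\ell)$ queries, each of width at most $2^N(e_{\ell-1}+1)^2$.

The value in each constraint is either an input value or a field element read from the proof. So the checks are at most $2^N(7+N)$ linear equations, with coefficients determined by the points and the coins. By Claim~\ref{clm:deg}, the size is $(m2^\ell)^{O(1)}$.

\medskip\noindent\textbf{Completeness.}
Put $P_{(I_0)}=P$. For $\sigma'=(\sigma,J)$ as in Step 2, put $g_{\sigma'}=P_\sigma\circ\Gamma$. If $i+1<\ell$, also put $P_{\sigma'}=\Psi_i(g_{\sigma'})$. Let each table $T_\sigma$ be the restriction of $P_\sigma$. These objects depend only on the permitted coins, because $\Gamma$ is determined by the end of the first part of $J$.

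Suppose inductively that $P_\sigma$ has degree at most $d_i$ and satisfies the constraints of $\sigma$. Then $g_{\sigma'}$ has degree at most $e_i$ and satisfies \eqref{eq:old} and \eqref{eq:new}. If $i+1<\ell$, Observation~\ref{obs:kron} shows that $P_{\sigma'}$ has degree at most $d_{i+1}$ and satisfies the constraints of $\sigma'$. So all checks pass.

\medskip\noindent\textbf{Soundness.}
The list of the commitment is $\cL_{D_0}(T_{(I_0)})$. It has the required size and degree by Claim~\ref{clm:deg}. Fix the points, the values and the opening.

Call a thread $\sigma$ of length $i<\ell$ \emph{valid} if some member of $\cL_{D_i}(T_\sigma)$ satisfies all constraints of $\sigma$. Call a thread of length $\ell$ valid if it passes the check in Step 2(a). The validity of a thread is determined by the coins up to the end of its last interval. We assume that $(I_0)$ is invalid, and bound the probability that all threads of length $\ell$ are valid.

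\begin{claim}\label{clm:step}
Let $\sigma'=(\sigma,J)$ be a thread. Fix any setting of the coins before $J$ for which $\sigma$ is invalid. Then $\sigma'$ is valid with probability at most $8|\K_J|^{-\alpha/2}$.
\end{claim}
\begin{proof}
Let $\sigma$ have length $i$ and end in $I$. The table $T_\sigma$, the constraints of $\sigma$, and the points $\bx_1,\dots,\bx_r$ are now fixed. We define a bivariate polynomial $g$ of degree at most $D_i$ from the first two parts of the coins in $J$.

If $i+1=\ell$, let $g=g_{\sigma'}$. Otherwise, let $P'$ be the first member of $\cL_{D_{i+1}}(T_{\sigma'})$, in some fixed order, with $P'(\bz_J)=T_{\sigma'}(\bz_J)$. If there is none, let $P'=0$. Put $g=P'\circ\Phi_i$, which has degree at most $e_iD_{i+1}=D_i$. The list $\cL_{D_{i+1}}(T_{\sigma'})$ is determined before $\bz_J$ is read. So two of its members collide at $\bz_J$ with probability at most $|\K_J|^{2/10}\cdot|\K_J|^{1/10}/|\K_J|=|\K_J|^{-7/10}$. If there is no collision, then $P'$ is the only member that can satisfy the last constraint of $\sigma'$.

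In both cases, barring a collision, the validity of $\sigma'$ implies that $g$ satisfies \eqref{eq:old} and \eqref{eq:new}. Then $g\ne P\circ\Gamma$ for every $P\in\cL_{D_i}(T_\sigma)$, since otherwise \eqref{eq:old} would make $\sigma$ valid. Together with \eqref{eq:new}, this is the event of Lemma~\ref{lem:surface}.

To bound the probability of that event, fix all coins in $J$ except those that give $\ba,\bb,u,\lambda$. Then $g$ is a function of $(\ba,\bb)$ alone. Lemma~\ref{lem:surface} gives the bound $7|\K_I|^{-\alpha}\le7|\K_J|^{-\alpha/2}$. Adding the probability of a collision proves the claim.
\end{proof}

Call a dyadic interval $J$ \emph{bad} if there is a valid thread $(\sigma,J)$ with $\sigma$ invalid. This event is determined by the coins up to the end of $J$. We have $\log|\K_J|\ge w/N$ and $N=O(\log w)$. So a union bound over threads gives, for every setting of the coins before $J$,
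\[
\Pr[J\text{ is bad}]\ \le\ 2^N\cdot8|\K_J|^{-\alpha/2}\ \le\ |\K_J|^{-\alpha/4}\ =\ |\F|^{-\alpha|J|/(4N)}.
\]
Now fix pairwise disjoint dyadic intervals $J_1,\dots,J_k$, and reveal the coins from left to right. Multiplying the conditional bounds gives
\[
\Pr[J_1,\dots,J_k\text{ are all bad}]\ \le\ |\F|^{-\alpha(|J_1|+\dots+|J_k|)/(4N)}.
\]
The maximal bad intervals are pairwise disjoint and cover all bad intervals. There are at most $2^{4N}$ sets of dyadic intervals. Hence the union of the bad intervals has length at least $N/16$ with probability at most $2^{4N}|\F|^{-\alpha/64}\le|\F|^{-\beta}$.

If the union is shorter than $N/16$, then Lemma~\ref{lem:avoid} gives a thread of length $\ell$ with no bad interval. Its prefix $(I_0)$ is invalid, so by induction all of its prefixes are invalid. In particular the whole thread is invalid, and the verifier rejects.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:avoid}}\label{sec:avoid}

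\begin{proof}
Say that two intervals \emph{touch} if their closures meet. Working from long intervals to short ones, declare a dyadic interval $J$ with $|J|\ge2$ to be \emph{split} if all of the following hold:
\begin{enumerate}
\item[(i)] neither half of $J$ belongs to $\cB$;
\item[(ii)] $J$ is not of the form $[0,2^j)$ with $2^j<N$;
\item[(iii)] every dyadic interval of length $2|J|$ that touches $J$ is split.
\end{enumerate}
Unit intervals are not split. Both dyadic intervals of length $N$ are split, because their halves are too long to belong to $\cB$ and (iii) is vacuous for them. By (iii), the parent of any shorter split interval is split. Call a dyadic interval a \emph{leaf} if its parent is split and it is not. The leaves partition $[0,2N)$, and by (i) none of them belongs to $\cB$.

We first check that the leaves, read from left to right, follow one another. By (ii) the first leaf is $[0,N/2)$, which follows $I_0$. Suppose that $J$ and $J'$ are adjacent leaves with $|J|\ge4|J'|$. The ancestor of $J'$ of length $|J|/2$ is split and touches $J$. Then (iii) forces $J$ to be split, a contradiction.

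It remains to find at least $\ell$ leaves. Let $E\subseteq[N,2N)$ be a unit dyadic interval that is not a leaf. Its parent $J_1$ is not split. As long as $J_k$ violates (iii), choose an unsplit interval $J_{k+1}$ of length $2|J_k|$ that touches it. This process stops at an interval $J_s$ that violates (i) or (ii). Every point of $E$ is within distance $|J_1|+\dots+|J_{s-1}|<|J_s|$ of $J_s$.

If $J_s$ violated (ii), we would have $J_s\subseteq[0,N/2)$ and so $E\subseteq[0,N)$, which is false. Thus $J_s$ has a half $B\in\cB$, and every point of $E$ is within distance $3|B|$ of $B$. This stays true when we replace $B$ by the maximal member of $\cB$ containing it. The maximal members are disjoint, so their neighborhoods have total length less than $7N/16$. Therefore more than $N/2\ge\ell$ of the unit intervals in $[N,2N)$ are leaves. The root interval and the first $\ell$ leaves form the required thread.
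\end{proof}

\section{Shrinking a Verifier}\label{sec:shrink}

We now use an evaluation scheme to replace the circuit of a verifier by a much smaller one. Each old query becomes a query for a single field element, and the error grows only additively.

\begin{theorem}\label{thm:shrink}
Let $\cV$ be a verifier over $\F$ with perfect completeness, error $\eps$, size $S\ge4$, and $Q\le|\F|^{1/40}$ queries. Let $p\ge1$ be an integer, put
\[
h=\lceil S^{1/p}\rceil,\qquad m=6p+2,\qquad d=5ph,
\]
and assume that $d\le|\F|^{1/40}$. Suppose there is an evaluation scheme for $(m,d)$ with $r'$ coins, $Q'$ queries and size $S'$. Then the same language has a verifier with perfect completeness and error $\eps+2|\F|^{-\beta}$. It tosses $5pw+r'$ more coins than $\cV$, makes $Q+Q'+1$ queries, and has size $O(Q)+S'$.
\end{theorem}

\paragraph{Setup.}
Fix $H\subseteq\F$ of size $h$, and identify $\{1,\dots,S\}$ with a subset of $H^p$. For $j\in H^p$, let $L_j$ be the low-degree extension of the indicator function of $j$.

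Fix the coins $R$ of $\cV$. Let $i_1,\dots,i_Q$ be the positions it queries, and number the wires of its circuit by elements of $\{1,\dots,S\}$. Let $B(j,l)$ stand for the $l$-th field element at position $i_j$, and let $A(z)$ stand for the value of wire $z$. Then $\cV$ accepts the answers $B$ if and only if some $A$ satisfies these equations:
\begin{itemize}
\item $A(z)=B(j,l)$, if $z$ is the input wire for the $l$-th element of the $j$-th query;
\item $A(z)=c_0+c_1A(x)+c_2A(y)+c_3A(x)A(y)$, if $z$ is a gate with inputs $x,y$ and constants $c_0,\dots,c_3$;
\item $A(z)=0$, if $z$ is an output gate.
\end{itemize}
Attach the equations to the triples $(j,l,z)$, $(x,y,z)$ and $(z,z,z)$ in $H^{3p}$, respectively. No triple receives two equations. Write $\bX=(\bX_1,\bX_2,\bX_3)$ for three blocks of $p$ variables. Taking low-degree extensions of the coefficients of the equations, we obtain polynomials $E_0(\bX),\dots,E_5(\bX)$, determined by $R$, with the following property. Polynomials $A$ and $B$ satisfy all the equations if and only if
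\[
G_{A,B}(\bX)=E_0+E_1A(\bX_1)+E_2A(\bX_2)+E_3A(\bX_3)+E_4A(\bX_1)A(\bX_2)+E_5B(\bX_1,\bX_2)
\]
vanishes on $H^{3p}$.

We pack $A$, $B$ and a vanishing certificate into one polynomial. For any $m$-variate $P(\bX;\bY;W_1,W_2)$, where $\bY$ has $3p$ variables, define
\begin{gather*}
A_P(\bX_1)=P(\bX_1,\bo,\bo;\bo;1,0),\qquad B_P(\bX_1,\bX_2)=P(\bX_1,\bX_2,\bo;\bo;0,1),\\
M_P(\bX,\bY)=P(\bX;\bY;0,0),\qquad G_P=G_{A_P,B_P}.
\end{gather*}

\paragraph{Expected proof.}
Start with a proof that $\cV$ always accepts. The new proof has three components.
\begin{enumerate}
\item For each old position $i$, a table $f_i:\F^p\to\F$. It is the low-degree extension of the vector stored at $i$, padded with zeros to a function on $H^p$.
\item For each $R$, a commitment to $P=M(\bX,\bY)+W_1A(\bX_1)+W_2B(\bX_1,\bX_2)$. Here $A$ is the low-degree extension of the wire values, padded with zeros. Next, $B=\sum_{j=1}^QL_j(\bX_1)f_{i_j}(\bX_2)$, and $M$ is the certificate of Fact~\ref{fact:cert} for $G_{A,B}$.
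\item For each $(R,\bx,\bzeta,\bxi)$ as in Algorithm~\ref{alg:shrink}, a position holding the four values $v_1,\dots,v_4$ of that algorithm, and an opening for its seven claims.
\end{enumerate}

\begin{algorithm}[The smaller verifier]\label{alg:shrink}
Sample $R$, a point $\bx=(\bx_1,\bx_2,\bx_3)\in\F^{3p}$, and points $\bzeta,\bxi\in\F^p$. Read $v_1,\dots,v_4$ and $f_{i_1}(\bxi),\dots,f_{i_Q}(\bxi)$. With fresh coins, run the evaluation scheme on the commitment of $R$ and these seven claims, each of which prescribes one value of $P$:
\begin{gather}
A_P(\bx_1)=v_1,\qquad A_P(\bx_2)=v_2,\qquad A_P(\bx_3)=v_3,\qquad B_P(\bx_1,\bx_2)=v_4,\label{eq:four}\\
M_P(\bx,\bo)=0,\label{eq:zero}\\
M_P(\bx,Z_H(\bx))=E_0(\bx)+E_1(\bx)v_1+E_2(\bx)v_2+E_3(\bx)v_3+E_4(\bx)v_1v_2+E_5(\bx)v_4,\label{eq:cert}\\
B_P(\bzeta,\bxi)=\textstyle\sum_{j=1}^QL_j(\bzeta)f_{i_j}(\bxi).\label{eq:hash}
\end{gather}
\end{algorithm}

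\begin{proof}[Proof of Theorem~\ref{thm:shrink}]
The right-hand sides above are computed with $O(Q)$ gates. The bounds on coins, queries and size follow.

\medskip\noindent\textbf{Completeness.}
The honest $P$ has degree at most $5ph=d$. Since $M(\bX,\bo)=0$, we have $A_P=A$, $B_P=B$ and $M_P=M$. So all seven claims hold, and the scheme accepts.

\medskip\noindent\textbf{Soundness.}
Fix a no-instance and any new proof, and write $q=|\F|$. Let $\cL_R$ be the list of the commitment of $R$. For an old position $i$, let $\cM_i$ be the set of $p$-variate polynomials of degree at most $q^{1/10}$ that have agreement at least $q^{-1/4}$ with $f_i$. By Fact~\ref{fact:list}, $|\cM_i|\le2q^{1/4}$.

For each $\bxi$ we define a proof $\pi_{\bxi}$ for $\cV$. If exactly one $f\in\cM_i$ satisfies $f(\bxi)=f_i(\bxi)$, then position $i$ holds $f(1),f(2),\dots$, up to its width. Otherwise it holds zeros. The proof $\pi_{\bxi}$ does not depend on $R$. So $\cV$ accepts $\pi_{\bxi}$ with probability at most $\eps$ over $(R,\bxi)$.

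Fix $R$, and consider four exceptional events over the choice of $\bx,\bzeta,\bxi$.
\begin{enumerate}
\item For some $P\in\cL_R$, one of $M_P(\bX,\bo)$ and $M_P(\bX,Z_H(\bX))-G_P(\bX)$ is a nonzero polynomial that vanishes at $\bx$. Both have degree at most $q^{1/8}$, so this has probability at most $2q^{1/10+1/8-1}$.
\item For some $P\in\cL_R$, the polynomial $B_P(\bX_1,\bxi)-\sum_jL_j(\bX_1)f_{i_j}(\bxi)$ is nonzero and vanishes at $\bzeta$. This has probability at most $q^{1/10+1/10-1}$.
\item For some $P\in\cL_R$ and $j\le Q$, we have $B_P(j,\cdot)\notin\cM_{i_j}$ and yet $B_P(j,\bxi)=f_{i_j}(\bxi)$. This has probability at most $q^{1/10}\cdot Q\cdot q^{-1/4}\le q^{-1/8}$.
\item For some $j\le Q$, two distinct members of $\cM_{i_j}$ agree at $\bxi$. This has probability at most $Q\cdot2q^{1/2}\cdot q^{1/10-1}\le2q^{-3/8}$.
\end{enumerate}
Their total probability is at most $2q^{-1/8}\le q^{-\beta}$.

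Suppose that none of them occurs and that some $P\in\cL_R$ satisfies all seven claims. By \eqref{eq:four}--\eqref{eq:cert}, both polynomials in event 1 vanish at $\bx$, so both are zero. By Fact~\ref{fact:cert}, $G_P$ vanishes on $H^{3p}$. Hence the circuit of $\cV$ accepts the answers $B_P(j,l)$.

By \eqref{eq:hash}, the polynomial in event 2 vanishes at $\bzeta$, so it is zero too. Evaluating it at $j$ gives $B_P(j,\bxi)=f_{i_j}(\bxi)$ for every $j\le Q$. Since events 3 and 4 do not occur, $B_P(j,\cdot)$ is the unique member of $\cM_{i_j}$ with this property. So the answers $B_P(j,l)$ are those of $\pi_{\bxi}$, and $\cV$ accepts $\pi_{\bxi}$ on coins $R$.

It follows that some member of $\cL_R$ satisfies all seven claims with probability at most $\eps+q^{-\beta}$. When none does, the evaluation scheme accepts with probability at most $q^{-\beta}$.
\end{proof}

We record what the two schemes of Section~\ref{sec:scheme} give. For $m$ and $d$ as in Theorem~\ref{thm:shrink}, we have $\log\log d\le\log\log S+O(\log(p+1))$. For $p=1$, we have $\binom{m+d}{m}=O(S^8)$.

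\begin{corollary}\label{cor:shrink}
There is an absolute constant $C_1\geq1$ such that the following holds. Let $\cV,Q,S,p$ be as in Theorem~\ref{thm:shrink}, with $6p+2\le w^2$. Each of these transformations preserves perfect completeness and adds at most $2|\F|^{-\beta}$ to the error.
\begin{enumerate}
\item[(a)] With $O(pw)$ more coins, we obtain $Q+O(\ell)$ queries and size $O(Q)+(p2^\ell)^{C_1}$, for some $\ell=O\big(1+\log\log S/\log(p+1)\big)$.
\item[(b)] For $p=1$, with $O(S^8w)$ more coins, we obtain size $O(Q)$.
\end{enumerate}
\end{corollary}

\section{The PCP Verifier}\label{sec:pcp}

We begin with the verifier that reads the whole coloring, and shrink it three times.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $t\ge2$. We may also assume that $n$ exceeds an absolute constant, since smaller graphs can be decided directly. All implied constants below are independent of $t$.

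\medskip\noindent\textbf{Choice of parameters.}
Put $k=(\log n)^{1/t}$. Then $2\le k\le\sqrt{\log n}$, $\log\log n=t\log k$, and $\eps=2^{-(\log n)/k}$. Let $w$ be the least power of two with $w\ge(2/\beta)(\log n)/k$. Then
\[
kw=O(\log n),\qquad 2^{\sqrt{\log n}}\le|\F|\le(1/\eps)^{4/\beta},\qquad 6|\F|^{-\beta}\le6\eps^2\le\eps.
\]
It suffices to construct a verifier over $\F$ with perfect completeness, $O(\log n)$ coins, error $6|\F|^{-\beta}$ and size $O(t)$.

\medskip\noindent\textbf{The initial verifier.}
The proof is one position of width $n$, holding a color $\chi_v\in\F$ for each vertex $v$. The verifier checks that $\chi_v^3=1$ for each vertex, and that $(\chi_u-\chi_v)^3=1$ for each edge $\{u,v\}$. The cube roots of unity in $\F$ are the three nonzero elements of the subfield $\F_4$. So these equations say exactly that $\chi$ is a proper 3-coloring. This verifier has no coins, one query, error $0$, and size at most $n^3$.

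\medskip\noindent\textbf{The first application.}
Apply Corollary~\ref{cor:shrink}(a) with $S=n^3$ and $p=\lceil k\rceil$. Its hypotheses hold, because $6p+2\le w^2$ and
\[
\log d\ \le\ \frac{3\log n}{k}+O(\log\log n)\ \le\ \frac{4\log n}{k}\ \le\ \frac{w}{40}.
\]
Here $\ell=O(1+\log\log n/\log k)=O(t)$. The result has $O(kw)=O(\log n)$ coins, $O(t)$ queries, and size
\[
S_1\le(k2^t)^{O(1)}\le(\log n)^{O(1)}.
\]
In the remaining applications, $Q$ and $S$ are at most $(\log n)^{O(1)}$ and $p\le\lceil k\rceil$. Since $|\F|\ge2^{\sqrt{\log n}}$, the hypotheses continue to hold. We distinguish two cases.

\medskip\noindent\textbf{Case 1: $k\le t^8$.}
This case contains Corollary~\ref{cor:main}. We have $S_1\le2^{O(t)}$. Apply part (a) with $p=1$. Then $\ell=O(\log t)$, so we obtain $O(t)$ queries and size $t^{O(1)}$. Apply part (a) with $p=1$ once more. Now $\ell=O(\log\log(4t))$, and the size becomes $O(t)+(\log(4t))^{O(1)}=O(t)$. These two applications use $O(w)$ coins.

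\medskip\noindent\textbf{Case 2: $k>t^8$.}
We have $\log S_1=O(t+\log k)=O(k)$. Apply part (a) with $p=\lceil k^{1/(8C_1)}\rceil$. Then $\ell=O(1)$, so we obtain $O(t)$ queries and size
\[
S_2=O(t)+O(p^{C_1})=O(k^{1/8}).
\]
Now apply part (b), which gives size $O(t)$. These two applications use $O(pw+S_2^8w)=O(kw)$ coins.

\medskip
In both cases we made three applications in total. The final verifier therefore has perfect completeness, error at most $6|\F|^{-\beta}\le\eps$, $O(\log n)$ coins, and size $O(t)$. It reads $O(t)$ symbols of the alphabet $\F$ and runs in time $\poly(n)$.
\end{proof}

\appendix

\section{Proofs from Sections~\ref{sec:prelim} and~\ref{sec:tools}}\label{app:proofs}

\begin{proof}[Proof of Fact~\ref{fact:list}]
Suppose there are $\Lambda=\lceil2/\delta\rceil\le3/\delta$ such polynomials. Any two of their sets of agreement with $T$ meet in at most a $\delta^2/5$ fraction of $\K^m$. Inclusion--exclusion gives $1\ge\Lambda\delta-\Lambda^2\delta^2/10\ge2-9/10$, a contradiction.
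\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:line}]
Write $\delta=q^{-\alpha}$. Since $D+1\le q^{1/2}$, we have $(D+1)/q\le\delta$ and $((D+1)/q)^\tau<\delta$. Define $T'(\by)=y_1^{D+1}$ if $\by$ is explained, and $T'(\by)=T(\by)$ otherwise.

Every polynomial $P$ of degree at most $D$ has agreement less than $2\delta$ with $T'$. Indeed, the explained points contribute at most $(D+1)/q$. The other points contribute nothing if $P\in\cL_D(T)$, and less than $\delta$ otherwise.

Suppose that the lemma fails. Then $g_{\ba,\bb}(\lambda)=T'(\ba+\lambda\bb)$ with probability more than $6\delta$. We pass to a $\K$-valued table by the familiar device of adding variables (see, e.g., \cite{NW19}). Fix a basis $\omega_1,\dots,\omega_s$ of $\F$ over $\K$. Write $T'=\sum_i\omega_iT_i$ and $g_{\ba,\bb}=\sum_i\omega_ig_{\ba,\bb,i}$, with $T_i:\K^m\to\K$ and $g_{\ba,\bb,i}\in\K[\lambda]$. Define $f:\K^{m+s}\to\K$ by
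\[
f(\by,\bc)=\sum_{i=1}^sc_iT_i(\by).
\]
To the parametrized line $(\ba,\ba')+\lambda(\bb,\bb')$, assign the polynomial $\sum_i(a_i'+\lambda b_i')\,g_{\ba,\bb,i}(\lambda)$. It has degree at most $D+1$, and it agrees with $f$ at $\lambda$ whenever $g_{\ba,\bb}(\lambda)=T'(\ba+\lambda\bb)$.

The direction $(\bb,\bb')$ is zero with probability at most $1/q\le\delta$. Discard this case, and for each line keep the parametrization whose polynomial has the largest agreement with $f$. This gives an assignment to lines that passes the test of Theorem~\ref{thm:ldt} with probability at least $5\delta$. That theorem, with $\eps_0=\delta$, gives a polynomial $F(\bY,\mathbf C)$ over $\K$ of degree at most $D+1$ that has agreement at least $4\delta$ with $f$.

For a fixed $\by$, if $F(\by,\mathbf C)$ and $\sum_iC_iT_i(\by)$ are different polynomials, then they agree on at most a $\delta$ fraction of $\K^s$. So they are the same polynomial for at least a $3\delta$ fraction of the points $\by$. Let $F_i(\bY)$ be the coefficient of the monomial $C_i$ in $F$. It has degree at most $D$, and $F_i(\by)=T_i(\by)$ at all of these points. Thus $\sum_i\omega_iF_i$ has degree at most $D$ and agreement at least $3\delta$ with $T'$, a contradiction.
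\end{proof}

\end{document}
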